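\documentclass[letterpaper]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spn}{span}

\begin{document}

\begin{center}
{\LARGE Collapsing symplectic manifolds and $\vartheta$-functions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine which closed prequantizable symplectic manifolds $(M^{2n},\omega)$ collapse, with bounded curvature and diameter, through rescaled compatible metrics. They are exactly those which carry a certain coisotropic fibration, with two-step nilpotent fibres and an integral affine base. Abelian varieties and the Kodaira--Thurston manifold are the first examples. On every other such manifold, a bound on curvature times squared diameter bounds the diameter by a power of the volume. If the volume is bounded as well, only finitely many symplectomorphism types lie outside this class.

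We also prove a symplectic version of Gromov's theorem on almost flat manifolds. A symplectic nilmanifold has almost flat compatible metrics if and only if its Lie algebra has a Lagrangian ideal with a suitable flag, and some nilmanifolds have none. On all the collapsed manifolds, almost K\"{a}hler quantization works at every level $k\geq1$ and is approximated by periodized Gaussians, as in the classical theory of $\vartheta$-functions.
\end{abstract}

\section{Introduction}

A polarized abelian variety can be made very long without changing its symplectic form. One shrinks a family of isotropic subtori and stretches the conjugate directions. The $\vartheta$-series then becomes a sum of well separated Gaussians. Kirwin and Uribe \cite{KU} showed that much of the theory of $\vartheta$-functions survives on the Kodaira--Thurston manifold, which is symplectic but not K\"{a}hler. They found that certain ideals of a nilpotent Lie algebra produce Lagrangian torus fibrations, and they expected their constructions to extend to other nilmanifolds.

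The purpose of this paper is to identify the class of symplectic manifolds to which these examples belong. We assume no group action and no fibration, only a bound on the curvature of a compatible metric. We will see that if the manifold is long enough, then the nilpotent group, the lattice and the isotropic tori are forced to appear.

The reason is an uncertainty principle. Collapsing theory attaches to a collapsed metric a list of lengths $\lambda_1\leq\dots\leq\lambda_{2n}$, one for each direction. If the periods of the symplectic form lie in $\hbar\mathbb{Z}$, we will show that $\lambda_j\lambda_{2n+1-j}\geq c\hbar$ for every $j$. The volume controls the product of all the lengths, so each of these inequalities is nearly an equality. This leaves room for very few Lie brackets.

\subsection{Main results}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n\geq4$, and $[\omega]$ is an integral class. We put $V=\int_M\omega^n$, a positive integer. A metric $g$ is \textit{compatible} if $g=\omega(\cdot,J\cdot)$ for an almost complex structure $J$. Every compatible metric has volume $V/n!$. We write $|\sec_g|$ for the largest absolute value of its sectional curvatures, and
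\[
\kappa(g):=|\sec_g|\cdot\diam(g)^2 .
\]

\begin{definition}
\label{def:theta}
Let $1\leq r\leq n$. A \textbf{$\vartheta$-structure} of rank $r$ on $(M,\omega)$ consists of a simply connected Lie group $H$ of dimension $2n-r$, a connected central subgroup $A\supset[H,H]$ of dimension $r$, and a locally free symplectic action of $H$ on the universal cover $\widetilde{M}$, such that
\begin{enumerate}
\item the Lie algebras of vector fields $\mathfrak{a}\subset\mathfrak{h}$ satisfy $\omega(\mathfrak{a},\mathfrak{h})=0$,
\item the deck transformations preserve $\mathfrak{a}$ and $\mathfrak{h}$, and $H$ preserves the lift of some Riemannian metric on $M$, and
\item the group $\Lambda_H$ of elements of $H$ which act as deck transformations is cocompact in $H$, and $\Lambda_H\cap A$ is cocompact in $A$.
\end{enumerate}
\end{definition}

A finite cover of $M$ is then a fibre bundle over a closed integral affine $r$-manifold, whose fibres are coisotropic nilmanifolds of step at most two (Lemma \ref{lemma:bundle}). In particular $\pi_1(M)$ is infinite. Every nonsingular Lagrangian torus fibration defines a $\vartheta$-structure of rank $n$, by the flows of its action coordinates.

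\begin{theorem}
\label{thm:main}
For each $n$ and $K$ there is a constant $D=D(n,K)$ with the following property. If $(M,\omega)$ has a compatible metric $g$ with
\begin{equation}
\label{eqn:long}
\kappa(g)\leq K\qquad\text{and}\qquad\diam(g)\geq D\,V^{3n},
\end{equation}
then $(M,\omega)$ carries a $\vartheta$-structure.

Conversely, if $(M,\omega)$ carries a $\vartheta$-structure, then it has compatible metrics $g_t$ with $\kappa(g_t)$ bounded and $\diam(g_t)\rightarrow\infty$.
\end{theorem}

The constant $D$ comes from a compactness argument and is not effective. We do not claim that the exponent $3n$ is optimal. The two-step fibres, on the other hand, cannot be replaced by tori (see the Appendix).

\begin{corollary}
\label{cor:finite}
Fix $n$ and $K$.
\begin{enumerate}
\item For each $v$, among the manifolds $(M,\omega)$ with $V\leq v$ which have a compatible metric with $\kappa\leq K$, all but finitely many symplectomorphism types carry a $\vartheta$-structure.
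\item Suppose $\kappa(g_i)\leq K$ and $\diam(g_i)/V_i^{3n}\rightarrow\infty$. Then every Gromov--Hausdorff limit of the $(M_i,g_i)$, rescaled to diameter one, has dimension at most $n$.
\end{enumerate}
\end{corollary}

Our second result concerns the extreme case $\kappa\rightarrow0$. Every nilmanifold has Riemannian metrics with $\kappa\rightarrow0$ \cite{Gromov}. For compatible metrics there is an obstruction. By an \textit{adapted flag} in a nilpotent symplectic Lie algebra $(\mathfrak{n},\omega)$ we mean a chain of isotropic ideals $0=\mathfrak{v}_0\subset\mathfrak{v}_1\subset\dots\subset\mathfrak{v}_n$ such that
\[
\dim\mathfrak{v}_j=j\qquad\text{and}\qquad[\mathfrak{v}_j,\mathfrak{v}_{j-1}^{\perp}]=0,
\]
where $\perp$ denotes the symplectic orthogonal. Note that $\mathfrak{v}_n$ is a Lagrangian ideal.

\begin{theorem}
\label{thm:flat}
If $(M,\omega)$ has compatible metrics with $\kappa\rightarrow0$, then a finite cover of $M$ is symplectomorphic to a nilmanifold with a left-invariant symplectic form. A nilmanifold with an integral left-invariant symplectic form has compatible metrics with $\kappa\rightarrow0$ if and only if its Lie algebra has an adapted flag.
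\end{theorem}

The metrics in Theorem \ref{thm:flat} are not assumed to be invariant.

\paragraph{Example}
For $m\geq1$, let $M_m$ be the nilmanifold with the left-invariant coframe $\beta^1=dx$, $\beta^2=dy$, $\beta^3=dz+my\,dx$, $\beta^4=du$ and the integer lattice. Give it the form $\omega=\beta^1\wedge\beta^3+\beta^2\wedge\beta^4$. Then $V=2$, and $M_1$ is the Kodaira--Thurston manifold. The compatible metrics
\[
g_t=t^2\left((\beta^1)^2+(\beta^2)^2\right)+t^{-2}\left((\beta^3)^2+(\beta^4)^2\right)
\]
have diameter of order $t$ and $\kappa(g_t)=O(m^2t^{-4})$. In the dual basis, $\mathbb{R}X_3\subset\mathbb{R}X_3\oplus\mathbb{R}X_4$ is an adapted flag. Its Lagrangian ideal gives one of the two torus fibrations of \cite{KU}. Since $H_1(M_m)=\mathbb{Z}^3\oplus\mathbb{Z}/m$, the class in Corollary \ref{cor:finite}(1) is indeed infinite.\hfill$\square$

\subsection{Quantization}

Let $L\rightarrow M$ be a Hermitian line bundle with a connection of curvature $-2\pi i\omega$, and let $\Delta_k=\nabla^{\ast}\nabla$ act on sections of $L^{\otimes k}$. Guillemin and Uribe \cite{GU} proved that for large $k$ the operator $\Delta_k-2\pi nk$ has a band of bounded eigenvalues followed by a gap. The span $\mathcal{H}_k$ of this band is the almost K\"{a}hler quantization of $M$ \cite{BU}. On the Kodaira--Thurston manifold its elements are the $\vartheta$-functions of \cite{KU}.

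We compare the orthogonal projection $\Pi_k$ onto $\mathcal{H}_k$ with the operator
\[
(\Theta_ks)(x):=k^n\int_{T_xM}e^{-\pi k|\xi|^2/2}\;\tau_{\xi}^{-1}s(\exp_x\xi)\,d\xi ,
\]
where $\tau_\xi$ is parallel transport along $t\mapsto\exp_x(t\xi)$. On a flat torus $\Theta_k=\Pi_k$, and its kernel is the classical $\vartheta$-series: a sum of Gaussians over the geodesics which join two points.

\begin{theorem}
\label{thm:theta}
There are constants $c,C>0$ and a function $\eta$ with $\eta(\delta)\rightarrow0$ as $\delta\rightarrow0$, all depending only on $n$, such that whenever $|\sec_g|\leq ck$,
\begin{enumerate}
\item the spectrum of $\Delta_k-2\pi nk$ lies in $[0,C|\sec_g|]\cup[2\pi k,\infty)$, and the number of eigenvalues in the first interval is the Riemann--Roch number of $L^{\otimes k}$, and
\item $\Vert\Pi_k-\Theta_k\Vert_{L^2\rightarrow L^2}\leq\eta(|\sec_g|/k)$.
\end{enumerate}
If \eqref{eqn:long} holds with $D(n,K)$ sufficiently large, then this applies to every $k\geq1$, and $\dim\mathcal{H}_k=k^nV/n!$.
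\end{theorem}

\subsection{Earlier work}

We rely on the structure theory of Fukaya \cite{Fukaya} and of Cheeger, Fukaya and Gromov \cite{CFG}, which extends the theorem of Gromov \cite{Gromov} and Ruh \cite{Ruh} on almost flat manifolds. The reader will find a survey in \cite{Rong}. That theory provides nilpotent symmetries, but they may have any step and may have singular orbits. We average forms over these symmetries as Lott does \cite{Lott}.

The closest symplectic result we know is due to Fang and Rong \cite{FR}; see also \cite[Theorem 3.8]{Rong}. It says that symplectic manifolds with finite fundamental group do not collapse with bounded curvature and diameter. Collapsing of K\"{a}hler metrics with bounded curvature was studied by Ruan \cite{Ruan}. Zhang \cite{Zhang} constructed special Lagrangian fibrations in collapsed regions of Calabi--Yau manifolds. The expectation that long polarized Calabi--Yau manifolds fibre over affine spaces is formulated in \cite{KS}. Theorem \ref{thm:main} proves a statement of this kind for arbitrary almost K\"{a}hler metrics, under a curvature bound which rules out singular fibres.

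The metrics in the converse part of Theorem \ref{thm:main} generalize the adiabatic family of a Lagrangian fibration, used for quantization by Yoshida \cite{Yoshida}. Nilpotent symplectic Lie algebras without Lagrangian ideals were discovered by Baues and Cort\'{e}s \cite{BC}. Part (1) of Theorem \ref{thm:theta} follows the method of Ma and Marinescu \cite{MM}, with attention to the constants. Gaussian asymptotics of $\Pi_k$ are known for bounded geometry \cite{KMM}; the point of part (2) is that it needs no bound on the injectivity radius.

\subsection{Summary}

In Section \ref{sec:prelim} we recall the facts we need about nilpotent lattices and collapsing. Section \ref{sec:structures} describes the geometry of a $\vartheta$-structure and proves the converse part of Theorem \ref{thm:main}.

The uncertainty principle is proved in Section \ref{sec:part1}. In Section \ref{sec:part2} we deduce from it Theorems \ref{thm:main} and \ref{thm:flat} and Corollary \ref{cor:finite}. Section \ref{sec:harmonic} contains the proof of Theorem \ref{thm:theta}. The Appendix treats a ten-dimensional example.

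\section{Preliminaries\label{sec:prelim}}

For a compatible metric, $\omega$ is harmonic and has constant length. The Weitzenb\"{o}ck formula therefore gives the pointwise bound
\begin{equation}
\label{eqn:nablaJ}
|\nabla\omega|^2\leq C(n)\,|\sec_g| .
\end{equation}
The curvature of the canonical Hermitian connection is the sum of a term linear in the Riemann tensor and a term quadratic in $\nabla J$. Hence it is also bounded by $C(n)|\sec_g|$.

\subsection{Nilpotent lattices}

Let $\Lambda$ be a lattice in a simply connected nilpotent Lie group $N$. The additive group $\mathcal{Z}\subset\mathfrak{n}$ generated by $\log\Lambda$ is a lattice, and there is a positive integer $q$, depending only on $\dim N$, such that
\begin{equation}
\label{eqn:q}
q\mathcal{Z}\subset\log\Lambda,\qquad q[\mathcal{Z},\mathcal{Z}]\subset\mathcal{Z}
\end{equation}
(see \cite[Chap. 6]{Segal}). The covolume of $\Lambda$ is the determinant of a Malcev basis, and such a basis lies in $\mathcal{Z}$. So the covolume of $\mathcal{Z}$ is at most that of $\Lambda$.

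\subsection{Collapsing with bounded diameter}

Let $G=SO(2n)$, and write $P\rightarrow M$ for the oriented frame bundle. We use the following form of the fibration theorem \cite{Fukaya}, \cite[Sections 2--4]{CFG}; compare \cite[Theorem 3.5]{Rong}.

\begin{theorem}
\label{thm:CFG}
Let $(M_i,h_i)$ be closed connected oriented Riemannian $2n$-manifolds with $|\sec|\leq1$, bounded diameter, and volume tending to zero. After passing to a subsequence, there are a closed Riemannian manifold $Y$ with an isometric $G$-action and $G$-equivariant fibre bundles $\pi_i:P_i\rightarrow Y$ with the following properties.
\begin{enumerate}
\item The fibre is a nilmanifold $\Lambda_i\backslash N_i$ of positive dimension, and both the structure group and $G$ act by affine maps. The right-invariant vector fields along the fibres form a locally constant sheaf $\mathfrak{n}_i$. It commutes with $G$ and projects injectively to a sheaf of vector fields on $M_i$.
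\item There is a metric on $P_i$ which is invariant under $G$ and $\mathfrak{n}_i$. Uniformly in $i$, it is bi-Lipschitz to the canonical metric, its curvature is bounded, and the projection to $(M_i,h_i)$ has bounded Hessian.
\item The fibres have uniformly bounded second fundamental form, and their intrinsic diameters tend to zero. The map $d\pi_i$ is uniformly bi-Lipschitz on their normal spaces.
\end{enumerate}
\end{theorem}

The metric in (2) induces an $\mathfrak{n}_i$-invariant metric on $M_i$. The sheaf is constant on $\widetilde{M}_i$, where it integrates to an isometric action of $N_i$. The lattice $\Lambda_i$ acts by deck transformations, and the monodromy of the sheaf preserves $\log\Lambda_i$.

\section{$\vartheta$-structures\label{sec:structures}}

\begin{lemma}
\label{lemma:bundle}
If $M$ carries a $\vartheta$-structure of rank $r$, then on a cover of degree at most $3^{4n^2}$ the $H$-orbits are the fibres of a fibre bundle. The fibres are quotients of $H$ by lattices, and the base is a closed integral affine $r$-manifold.
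\end{lemma}

\begin{proof}
The group $\pi_1(M)$ acts on the additive lattice generated by $\log\Lambda_H$. Let $\Gamma'$ be the subgroup which acts trivially modulo $3$. Suppose that $\gamma\in\Gamma'$ preserves an orbit $O=Hp$. Since $\Lambda_H$ acts cocompactly on $O$, a power of $\gamma$ comes from $\Lambda_H$. Thus the eigenvalues $\zeta$ of $\gamma$ on $\mathfrak{h}$ are roots of unity. As $(\zeta-1)/3$ is an algebraic integer, they are all $1$.

Choose $h\in H$ with $\gamma p=hp$. The isometry $h^{-1}\gamma$ fixes $p$. It is unipotent on $T_pO\simeq\mathfrak{h}$, and also on $T_p\widetilde{M}/T_pO\simeq\mathfrak{a}^{\ast}$, so it is the identity. Hence $\gamma$ acts as an element of $H$ and preserves every orbit. The orbits in $\Gamma'\backslash\widetilde{M}$ are therefore quotients of $H$ by lattices, with trivial holonomy, and they form a fibre bundle. The closed forms $\iota_X\omega$, for $X\in\log(\Lambda_H\cap A)$, are basic and define the integral affine structure.
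\end{proof}

\begin{proof}[Proof of the converse in Theorem \ref{thm:main}]
Polar decomposition of the invariant metric gives an $H$-invariant compatible pair $(g,J)$ on $M$. Let $\mathcal{A}$ be the distribution spanned by $\mathfrak{a}$. There is an orthogonal splitting $TM=\mathcal{A}\oplus\mathcal{E}\oplus J\mathcal{A}$ in which $\mathcal{A}\oplus\mathcal{E}$ is tangent to the $H$-orbits. For $t\geq1$, the metric
\[
g_t=t^{-2}g|_{\mathcal{A}}+g|_{\mathcal{E}}+t^2g|_{J\mathcal{A}}
\]
is compatible.

Choose local $H$-invariant $g$-orthonormal frames $a,e,x$ of the three summands. Their structure functions are constant on orbits. Each field $a$ is a combination of elements of $\mathfrak{a}$ with invariant coefficients, and $[\mathfrak{h},\mathfrak{h}]\subset\mathfrak{a}$. Hence
\[
[a,a']=[a,e]=0,\qquad [e,e'],\,[x,a]\in\mathcal{A},\qquad [x,e]\in\mathcal{A}\oplus\mathcal{E}.
\]
It follows that all structure functions of the $g_t$-orthonormal frame $ta,\ e,\ t^{-1}x$ are $O(t^{-1})$. Their derivatives vanish along $ta$ and $e$, and are $O(t^{-2})$ along $t^{-1}x$. Thus $|\sec_{g_t}|=O(t^{-2})$, while $\diam(g_t)\leq t\diam(g)$.

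Finally, the $g$-distance to one compact orbit is nonconstant and is constant along orbits. It is therefore $t^{-1}$-Lipschitz for $g_t$, so $\diam(g_t)\rightarrow\infty$.
\end{proof}

\subparagraph{Remark}
Since the Chern forms of $g_t$ tend to zero, the numbers $c_1[\omega]^{n-1}$, $c_1^2[\omega]^{n-2}$ and $c_2[\omega]^{n-2}$ vanish. If $\omega$ is a K\"{a}hler form, the Hodge index theorem and Yau's theorem then show that $M$ is covered by an abelian variety. So manifolds with $\vartheta$-structures are a symplectic counterpart of abelian varieties.\hfill$\square$

\section{Collapsing (Part I): the uncertainty principle\label{sec:part1}}

In this section $(M_i,\omega_i,g_i)$ is a sequence of integral symplectic manifolds with compatible metrics, and $\hbar_i>0$ are numbers such that
\begin{equation}
\label{eqn:standing}
\text{$\hbar_ig_i$ has $|\sec|\leq1$ and bounded diameter,}\qquad V_i\hbar_i\rightarrow0 .
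\end{equation}
We drop the index $i$ and pass to subsequences freely. The constants $c,C>0$ are independent of $i$, the symbol $o(\cdot)$ refers to $i\rightarrow\infty$, and all statements are for large $i$.

The form $\hbar\omega$ is compatible with $\hbar g$. Its periods lie in $\hbar\mathbb{Z}$, and its covariant derivative is bounded by \eqref{eqn:nablaJ}. The volume of $\hbar g$ is $V\hbar^n/n!$, so Theorem \ref{thm:CFG} applies. We measure lengths with the invariant metrics. For a germ $X$ of $\mathfrak{n}$ at $p\in M$, let $|X|_p$ be its length \emph{on $P$} at any point over $p$. This is a Euclidean norm on the stalk. We fix a base point and write $|X|$ for the norm there.

\subsection{The lattice and the invariant form}

\begin{lemma}
\label{lemma:killing}
We have $|[X,X']|_p\leq C|X|_p|X'|_p$, and $|\nabla X|\leq C|X|$ on $P$. Continuation along a path of bounded length changes the norm by a bounded factor.
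\end{lemma}

\begin{proof}
The metric of a fibre is left-invariant, so its scalar curvature is $-\frac14\sum|[e_a,e_b]|^2$ in an orthonormal basis. The Gauss equation bounds this, which gives the first claim.

For $X'\in\mathfrak{n}$ we have $X'|X|^2=2\langle[X',X],X\rangle$. For $w$ normal to the fibre we have $w|X|^2=-2\langle\nabla_XX,w\rangle$, which is controlled by the second fundamental form. So $\log|X|$ is uniformly Lipschitz, which is the last claim. Finally, $X$ is a Jacobi field along every geodesic, and the curvature is bounded. If $|\nabla X|/|X|$ were very large at a point, then $|X|$ would grow by a very large factor within a fixed small distance. This is excluded by the Lipschitz bound.
\end{proof}

Let $m=\dim\mathfrak{n}$. Let $\lambda_1\leq\dots\leq\lambda_m$ be the successive minima of the lattice $\mathcal{Z}$, attained by independent vectors $X_1,\dots,X_m\in\mathcal{Z}$. Put $\mathfrak{w}_j=\spn\{X_1,\dots,X_j\}$. Every vector of $\mathcal{Z}$ shorter than $\lambda_{j+1}$ lies in $\mathfrak{w}_j$.

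\begin{lemma}
\label{lemma:minima}
We have $\lambda_m\rightarrow0$ and $\lambda_1\cdots\lambda_m\leq CV\hbar^n$. If $\lambda_j=o(\lambda_{j+1})$, then $\mathfrak{w}_j$ is invariant under monodromy.
\end{lemma}

\begin{proof}
The group $\Lambda$ is generated by elements whose displacement is at most twice the diameter of a fibre. Since the brackets are bounded, their logarithms have norm $o(1)$. These logarithms and their iterated brackets span $\mathfrak{n}$, and by \eqref{eqn:q} bounded multiples of them lie in $\mathcal{Z}$. Thus $\lambda_m\rightarrow0$.

The volume of a fibre is the covolume of $\Lambda$. By Lemma \ref{lemma:killing}, all fibres have comparable volume. Since $Y$ is fixed, the coarea formula shows that this volume is comparable to $\vol(P)$, hence to $V\hbar^n$. Minkowski's second theorem gives the bound on the product.

The group $\pi_1(M)$ is generated by loops of bounded length. These carry $X_1,\dots,X_j$ to vectors of $\mathcal{Z}$ of norm at most $C\lambda_j<\lambda_{j+1}$.
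\end{proof}

\begin{lemma}
\label{lemma:average}
There is a uniformly bounded $\mathfrak{n}$-invariant symplectic form $\Omega$ on $M$ which is isotopic to $\hbar\omega$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the pullback of $\hbar\omega$ to $P$. Over a contractible $U\subset Y$, lift it to $N\times U$ and form the normalized average of $h^{\ast}\alpha$ over $h\in\Lambda\backslash N$. The transition maps are affine, so these averages define a global closed $\mathfrak{n}$-invariant form. It is $G$-basic because $G$ commutes with $\mathfrak{n}$. So it comes from a form $\Omega$ on $M$.

Averaging is a chain map onto the invariant forms, and is the identity on them. The inclusion of the invariant forms induces an isomorphism on cohomology, by Nomizu's theorem \cite{Nomizu} over each $U$ and the Mayer--Vietoris argument. So averaging preserves cohomology classes on $P$. Since $H^1(G;\mathbb{R})=0$, the map $H^2(M;\mathbb{R})\rightarrow H^2(P;\mathbb{R})$ is injective. Hence $[\Omega]=[\hbar\omega]$.

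At a given point, every coset has a representative $\exp X$ with $|X|=o(1)$. By Lemma \ref{lemma:killing}, $|\mathcal{L}_X\alpha|\leq C|X|$. Thus $|\Omega-\hbar\omega|=o(1)$, and Moser's theorem applies to the segment between the two forms.
\end{proof}

The integrality of $\omega$ will mostly be used in the following way. If $X,X'\in\mathcal{Z}$ commute, then the flows of $qX$ and $qX'$ sweep out a closed torus in $M$ through any given point. The function $\Omega(qX,qX')$ is constant on this torus and equals its area. Therefore
\begin{equation}
\label{eqn:periods}
[X,X']=0\quad\Longrightarrow\quad\Omega(X,X')\text{ is a constant in }q^{-2}\hbar\mathbb{Z}.
\end{equation}

\subsection{There are no singular orbits}

\begin{lemma}
\label{lemma:free}
The action of $N$ on $\widetilde{M}$ is locally free. In particular $m\leq2n$.
\end{lemma}

\begin{proof}
Let $\mathfrak{n}_p$ be the algebra of germs which vanish at $p\in M$. The flow of $X\in\mathfrak{n}_p$ preserves the norm $|\cdot|_p$. So $\operatorname{ad}X$ is both skew and nilpotent, and $X$ is central. In particular $\mathfrak{n}_p$ is locally constant along an orbit. If $p'$ is near $p$, then $\mathfrak{n}_{p'}$ fixes the point closest to $p'$ on the local orbit through $p$. Hence $\mathfrak{n}_{p'}\subset\mathfrak{n}_p$.

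Suppose that some $\mathfrak{n}_p\neq0$, and let $F$ be a component of the set where $\dim\mathfrak{n}_p$ is maximal. By the above, $F$ is closed and is locally the zero set of $\mathfrak{n}_p$. It is therefore a submanifold, and its tangent space is the fixed space of a nontrivial compact group of symplectic linear maps. So $F$ is a closed symplectic submanifold of dimension $2f\leq2n-2$. Integrality gives $\int_F\Omega^f\geq\hbar^f$, and thus
\[
\vol(F)\geq c\hbar^{n-1}.
\]

On the other hand, let $u\in P$ lie over $p$. Both $\mathfrak{n}_p$ and the Lie algebra of the stabilizer of $\pi(u)$ are identified with the intersection of the tangent spaces at $u$ to the fibre of $\pi$ and to the $G$-orbit. So the preimage of $F$ in $P$ is $\pi^{-1}(Y')$, where $Y'$ is a component of the set where the $G$-stabilizer has maximal dimension. There are finitely many such closed submanifolds $Y'$, and they do not depend on $i$. The fibres have volume at most $CV\hbar^n$, so the coarea formula gives $\vol(F)\leq CV\hbar^n$. This contradicts $V\hbar\rightarrow0$.
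\end{proof}

\subsection{Short loops}

The next lemma says that no direction is much shorter than $\hbar$. The last step of its proof is modeled on the fact that a closed radiant affine manifold has no parallel volume form \cite{FGH}.

\begin{lemma}
\label{lemma:short}
$\lambda_1\geq c\hbar$.
\end{lemma}

\begin{proof}
Suppose $\lambda_1=o(\hbar)$. Let $s\leq m$ be maximal with $\lambda_s=O(\lambda_1)$, and put $\mathfrak{u}=\mathfrak{w}_s$. By Lemma \ref{lemma:minima}, $\mathfrak{u}$ defines a locally constant subsheaf. For $a\leq s$ and any $b$, the vector $q[X_a,X_b]\in\mathcal{Z}$ has norm $O(\lambda_1\lambda_m)=o(\lambda_1)$, so it vanishes. Thus $\mathfrak{u}$ is central. By \eqref{eqn:periods}, $\Omega(\mathfrak{u},\mathfrak{u})=0$. The set $\mathcal{U}=\mathfrak{u}\cap\log\Lambda$ is a lattice in $\mathfrak{u}$, and all its minima are comparable to $\lambda_1$. We fix a reduced basis of $\mathcal{U}$ at the base point.

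Choose a prequantum connection for $\Omega/\hbar$. Each $X\in\mathcal{U}$ generates a loop through each point $p$. Let $\chi_p(X)\in\mathbb{R}/\mathbb{Z}$ be its holonomy. Since $\mathfrak{u}$ is isotropic, $\chi$ is a section of the flat torus bundle $\operatorname{Hom}(\mathcal{U},\mathbb{R}/\mathbb{Z})$. With the appropriate choice of sign,
\[
d\chi(X)=\hbar^{-1}\iota_X\Omega .
\]
In the transported basis, $\chi$ therefore changes by $O(\lambda_1/\hbar)=o(1)$ along any path of bounded length.

Let $R$ exceed the diameter by at least one, and let $S\subset GL_s(\mathbb{Z})$ be the set of monodromy matrices of loops of length at most $2R$. These loops generate $\pi_1(M)$. By Lemma \ref{lemma:killing} the entries of these matrices are bounded, so we may assume that $S$ is independent of $i$. We may also assume that the value of $\chi$ at the base point converges in $(\mathbb{R}/\mathbb{Z})^s$. Each element of $S$ moves this value by $o(1)$, so the limit is fixed by $S$. It therefore extends to a flat section $\chi_0$.

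In the bases transported along paths of length at most $R$, the difference $\chi-\chi_0$ is $o(1)$ everywhere. It has a unique small lift to $\mathbb{R}^s$, and the lifts obtained from two such paths agree because $S$ is a fixed finite set. Multiplying by $\hbar$, we obtain a global section $\mu$ of the flat bundle $\mathfrak{u}^{\ast}$ with
\[
d\langle\mu,X\rangle=\iota_X\Omega\qquad(X\in\mathfrak{u}).
\]

By Lemma \ref{lemma:free}, orthogonal projection onto the $\mathfrak{u}$-orbits defines a $\mathfrak{u}$-valued $1$-form $\theta$. Both $\theta$ and $\mu$ are $\mathfrak{u}$-invariant. So the global $1$-form $\beta=\langle\mu,\theta\rangle$ satisfies $\iota_Xd\beta=-\iota_X\Omega$ for all $X\in\mathfrak{u}$. Hence $\Omega+d\beta$ is everywhere degenerate, and
\[
0=\int_M(\Omega+d\beta)^n=\int_M\Omega^n>0,
\]
a contradiction.
\end{proof}

\begin{lemma}
\label{lemma:commute}
If $X,X'\in\mathcal{Z}$ and $|X||X'|=o(\hbar)$, then $[X,X']=0$ and $\Omega(X,X')=0$ identically.
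\end{lemma}

\begin{proof}
The vector $q[X,X']\in\mathcal{Z}$ has norm $o(\hbar)$, so it vanishes by Lemma \ref{lemma:short}. Now apply \eqref{eqn:periods} and evaluate at the base point.
\end{proof}

We complete the list of lengths by setting $\lambda_j=1$ for $m<j\leq2n$. These are the directions which do not collapse.

\begin{theorem}
\label{thm:uncertainty}
For $j=1,\dots,2n$,
\[
c\hbar\leq\lambda_j\lambda_{2n+1-j}\leq CV\hbar .
\]
\end{theorem}

\begin{proof}
Let $j\leq n$ and $j'=2n+1-j$. If $j'>m$, the lower bound follows from Lemma \ref{lemma:short}. Suppose $j'\leq m$ and $\lambda_j\lambda_{j'}=o(\hbar)$. Then $\Omega(\mathfrak{w}_j,\mathfrak{w}_{j'})=0$ by Lemma \ref{lemma:commute}. By Lemma \ref{lemma:free}, this gives two symplectically orthogonal subspaces of a tangent space whose dimensions add up to $2n+1$. That is impossible, so the lower bound holds.

The product of the $n$ numbers $\lambda_j\lambda_{j'}$ is at most $CV\hbar^n$, by Lemma \ref{lemma:minima}. The upper bound follows.
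\end{proof}

\section{Collapsing (Part II): the structure theorems\label{sec:part2}}

\subsection{Long manifolds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may take $K\geq1$. It suffices to consider a sequence with $\kappa(g)\leq K$ and $\diam(g)/V^{3n}\rightarrow\infty$, and to find $\vartheta$-structures along a subsequence. Put $\hbar=K/\diam(g)^2$. Then \eqref{eqn:standing} holds, and moreover $V^{6n}\hbar\rightarrow0$.

The $\mathfrak{n}$-orbits have diameter $o(1)$, whereas $\hbar g$ has diameter $\sqrt{K}$. So $m<2n$ and $\lambda_{2n}=1$. Theorem \ref{thm:uncertainty} then gives $\lambda_1\leq CV\hbar$.

Call $j$ a \textit{gap} if $V\lambda_j=o(\lambda_{j+1})$. We may assume that $\lambda_{j+1}\leq CV\lambda_j$ for all other $j$. If there were no gap $j\leq n$, we would have
\[
c\hbar\leq\lambda_n\lambda_{n+1}\leq CV^{2n-1}\lambda_1^2\leq CV^{2n+1}\hbar^2,
\]
which is false. Let $r$ be the largest gap with $r\leq n$. By Theorem \ref{thm:uncertainty},
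\begin{equation}
\label{eqn:gap}
\lambda_r\lambda_{2n-r}=\frac{\lambda_r}{\lambda_{r+1}}\,\lambda_{r+1}\lambda_{2n-r}=o(\hbar).
\end{equation}
Since $\lambda_r\lambda_{2n+1-r}\geq c\hbar$, it follows that $\lambda_{2n-r}=o(\lambda_{2n+1-r})$. In particular $2n-r\leq m$. Define
\[
\mathfrak{a}=\mathfrak{w}_r,\qquad\mathfrak{h}=\mathfrak{w}_{2n-r}.
\]
Both are invariant under monodromy by Lemma \ref{lemma:minima}. By \eqref{eqn:gap} and Lemma \ref{lemma:commute}, $[\mathfrak{a},\mathfrak{h}]=0$ and $\Omega(\mathfrak{a},\mathfrak{h})=0$.

We claim that $[\mathfrak{h},\mathfrak{h}]\subset\mathfrak{a}$. This is clear if $r=n$. If $r<n$, there is no gap among $r+1,\dots,n$, and so $c\hbar\leq\lambda_n\lambda_{n+1}\leq CV^{2n-3}\lambda_{r+1}^2$. Therefore
\[
\frac{\lambda_{2n-r}^2}{\lambda_{r+1}}\leq\frac{CV^2\hbar^2}{\lambda_{r+1}^3}\leq C\left(V^{6n-5}\hbar\right)^{1/2}\rightarrow0 .
\]
For $a,b\leq2n-r$, the vector $q[X_a,X_b]\in\mathcal{Z}$ is thus shorter than $\lambda_{r+1}$. Hence it lies in $\mathfrak{a}$, as claimed.

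The subalgebras $\mathfrak{a}$ and $\mathfrak{h}$ are spanned by elements of $\log\Lambda$, so $\Lambda$ meets $A=\exp\mathfrak{a}$ and $H=\exp\mathfrak{h}$ in lattices. The action of $H$ is isometric, and it is locally free by Lemma \ref{lemma:free}. We have found a $\vartheta$-structure for $\Omega$. The isotopy of Lemma \ref{lemma:average} carries it to one for $\omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
(1) Consider a sequence of such manifolds without $\vartheta$-structures. Their diameters are bounded above by Theorem \ref{thm:main}. Their volumes are at least $1/n!$, so by Bishop's inequality their diameters are also bounded below. Hence their curvatures are bounded. By Cheeger--Gromov compactness and \eqref{eqn:nablaJ}, a subsequence can be placed on a fixed manifold so that the forms converge uniformly to a nondegenerate form. The classes are integral and converge, so they are eventually constant. By Moser's theorem the forms are eventually isotopic.

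(2) The limit is bi-Lipschitz to $Y/G$. By Lemma \ref{lemma:free} the stabilizers in $Y$ are finite, so its dimension is $2n-m$. We saw above that $2n-m\leq r\leq n$.
\end{proof}

\subsection{Almost flat manifolds}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Suppose $\kappa(g_i)\rightarrow0$ on a fixed $(M,\omega)$. Choose $\hbar$ so that $\hbar g$ has $|\sec|\leq1$ and diameter tending to zero. Then $\hbar\rightarrow0$, because $\diam(g)$ is bounded below. So Section \ref{sec:part1} applies, with $V$ constant.

Now $Y/G$ is a point. So $N$ acts transitively and locally freely on the simply connected manifold $\widetilde{M}$, and $\widetilde{M}=N$. The finite cover $\Lambda\backslash N$ of $M$ carries the left-invariant form $\Omega$. This proves the first statement.

Next we construct an adapted flag. We have $m=2n$ and $\lambda_{2n}\rightarrow0$, so $X_1$ is central, as in Lemma \ref{lemma:short}. Some $\Omega(X_1,X_j)$ is nonzero, and \eqref{eqn:periods} gives $\hbar\leq C\lambda_1\lambda_{2n}$. Thus
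\begin{equation}
\label{eqn:better}
\hbar=o(\lambda_1).
\end{equation}
Group the $\lambda_j$ into maximal blocks of comparable size, and let $0=\mathfrak{f}_0\subset\dots\subset\mathfrak{f}_s=\mathfrak{n}$ be the corresponding spaces $\mathfrak{w}_j$. By Theorem \ref{thm:uncertainty}, the blocks are symmetric under $j\mapsto2n+1-j$, and the product of the sizes of two opposite blocks is comparable to $\hbar$. We obtain
\[
[\mathfrak{n},\mathfrak{f}_a]\subset\mathfrak{f}_{a-1},\qquad
\mathfrak{f}_a^{\perp}=\mathfrak{f}_{s-a},\qquad
[\mathfrak{f}_a,\mathfrak{f}_{s+1-a}]=0 .
\]
The first relation follows from $\lambda_{2n}\rightarrow0$, the second from Lemma \ref{lemma:commute}, and the third from \eqref{eqn:better}.

Refine the spaces $\mathfrak{f}_a$ with $2a\leq s$ to a complete isotropic flag $\mathfrak{v}_1\subset\dots\subset\mathfrak{v}_n$. For each $j$ there is an $a$ with $\mathfrak{f}_{a-1}\subset\mathfrak{v}_{j-1}\subset\mathfrak{v}_j\subset\mathfrak{f}_a$. Then $\mathfrak{v}_j$ is an ideal and $\mathfrak{v}_{j-1}^{\perp}\subset\mathfrak{f}_{s+1-a}$. So the flag is adapted for $\Omega$.

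Suppose that $M$ was given as a nilmanifold with a left-invariant form $\omega$. Malcev rigidity identifies its Lie algebra with $\mathfrak{n}$. By Nomizu's theorem, $\Omega-\hbar\omega=d\alpha$ for some $\alpha\in\mathfrak{n}^{\ast}$. The form $d\alpha$ vanishes on commuting pairs, and $\mathfrak{v}_j$ commutes with $\mathfrak{v}_j^{\perp}$. So $\mathfrak{v}_j^{\perp}$ is the same for $\Omega$ and $\omega$, and the flag is adapted for $\omega$.

Conversely, given an adapted flag, choose a symplectic basis $x_1,\dots,x_n,a_1,\dots,a_n$ with $\mathfrak{v}_k=\spn\{a_1,\dots,a_k\}$. The $a_k$ commute with each other. By nilpotency $[\mathfrak{n},a_k]\subset\mathfrak{v}_{k-1}$, and by assumption $[x_i,a_k]=0$ for $i\geq k$. So the $a_j$-component of $[x_i,a_k]$ vanishes unless $i,j<k$. Since $\omega$ is closed, the $x_k$-component of $[x_i,x_j]$ also vanishes unless $i,j<k$.

Put $w_j=1-3^{j-n-1}$. For $t\geq1$, let $g_t$ be the left-invariant metric which makes the basis orthogonal with $|x_j|=t^{w_j}$ and $|a_j|=t^{-w_j}$. It is compatible, and its diameter is $O(t^{w_1})$. In the orthonormal basis, each structure constant is either $O(t^{w_k-w_i-w_j})$ with $i,j<k$, or $O(t^{-w_i-w_j-w_k})$. We have $w_1+w_k<w_i+w_j$ for $i,j<k$, and $2/3\leq w_j<1$. So all structure constants are $o(t^{-w_1})$, and $\kappa(g_t)\rightarrow0$.
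\end{proof}

\section{Harmonic analysis\label{sec:harmonic}}

We now prove Theorem \ref{thm:theta}. Replacing $(g,\omega,L)$ by $(kg,k\omega,L^{\otimes k})$, we may assume that $k=1$ and that $\delta=|\sec_g|$ is small. We write $\Delta$, $\Pi$ and $\Theta$ without the index. Constants in this section depend only on $n$.

\subsection{The spectral gap}

Since $\omega$ is closed, $\Delta-2\pi n=2\bar{\partial}^{\ast}\bar{\partial}\geq0$. The same identity with coefficients in the spinor bundle shows that $\nabla^{\ast}\nabla\geq2\pi n-C\delta$ on $\Lambda^{0,\ast}\otimes L$. Let $\mathcal{D}$ be the spin$^c$ Dirac operator. It equals $\sqrt2(\bar{\partial}+\bar{\partial}^{\ast})$ up to a term of order zero and of size $O(\sqrt{\delta})$. The Lichnerowicz formula and \eqref{eqn:nablaJ} give
\begin{equation}
\label{eqn:lich}
\mathcal{D}^2=\nabla^{\ast}\nabla-2\pi n+4\pi\deg+O(\delta)\geq4\pi\deg-C\delta,
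\end{equation}
where $\deg$ multiplies a $(0,j)$-form by $j$. So $\ker\mathcal{D}$ consists of even forms, and its dimension $d$ is the Riemann--Roch number. The nonzero spectra of $\mathcal{D}^2$ on even and odd forms agree, so they lie above $4\pi-C\delta$.

Let $\psi=\psi_0+\psi_2+\cdots\in\ker\mathcal{D}$ have norm one. By \eqref{eqn:lich}, $\Vert\psi-\psi_0\Vert\leq C\sqrt{\delta}$ and $\Vert\nabla\psi_0\Vert\leq C$. The part of degree one of $\mathcal{D}\psi=0$ says that $\Vert\bar{\partial}\psi_0+\bar{\partial}^{\ast}\psi_2\Vert\leq C\sqrt{\delta}$. Also $\bar{\partial}^2\psi_0$ is a contraction of the Nijenhuis tensor with $\nabla\psi_0$. Hence
\[
\Vert\bar{\partial}\psi_0\Vert^2\leq|\langle\bar{\partial}^2\psi_0,\psi_2\rangle|+C\sqrt{\delta}\,\Vert\bar{\partial}\psi_0\Vert\leq C\delta+C\sqrt{\delta}\,\Vert\bar{\partial}\psi_0\Vert .
\]
The sections $\psi_0$ thus form a space of dimension $d$ on which the quadratic form of $\Delta-2\pi n$ is at most $C\delta$.

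A section $s$ orthogonal to this space is orthogonal to $\ker\mathcal{D}$. So $2\Vert\bar{\partial}s\Vert^2\geq(4\pi-C\sqrt{\delta})\Vert s\Vert^2$. The min-max principle now gives part (1).

\subsection{Periodized Gaussians}

For a function $Q_x(\xi)$ on $TM$, let $T_Q$ be the operator obtained by putting $Q$ in place of the Gaussian in $\Theta$. The geodesic flow preserves the Liouville measure. By the Cauchy--Schwarz inequality, this yields two bounds:
\begin{itemize}
\item if $|Q_x(\xi)|\leq\rho(|\xi|)$, then $\Vert T_Q\Vert\leq\int\rho(|\xi|)\,d\xi$, and
\item if each $Q_x$ is supported in the ball $B_R$, then $\Vert T_Q\Vert\leq\vol(B_R)^{1/2}\sup_x\Vert Q_x\Vert_{L^2}$.
\end{itemize}

For an even Schwartz function $f$, let $Q^f(\xi)$ be the kernel at the origin of $f(\sqrt{\Delta})$ on flat $\mathbb{C}^n$, in the radial gauge. The flat spectrum consists of the Landau levels $2\pi n+4\pi j$. The kernels of their projections are radial Laguerre functions, whose $L^1$-norms grow polynomially in $j$. So $f\mapsto Q^f$ is continuous from the Schwartz space to $L^1$.

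Choose $f_0$ equal to $1$ where $2\pi n\leq t^2\leq2\pi n+1$, and to $0$ where $t^2\geq2\pi n+2\pi$. By part (1), $f_0(\sqrt{\Delta})=\Pi$ on $M$. Also $Q^{f_0}=e^{-\pi|\xi|^2/2}$. Given $\varepsilon>0$, we can therefore approximate $f_0$ by an even $f$, with Fourier transform supported in some $(-R,R)$, such that
\[
\Vert f(\sqrt{\Delta})-\Pi\Vert<\varepsilon,\qquad\Vert T_{Q^f}-\Theta\Vert<\varepsilon .
\]
Here $f$ and $R$ depend only on $n$ and $\varepsilon$.

For small $\delta$, the map $\exp_x$ is a local diffeomorphism on $B_{2R}\subset T_xM$. Pull back the metric and the connection, and let $\Delta_x$ be the resulting Dirichlet operator. Solutions of the wave equation pull back to solutions, and they propagate with unit speed \cite{CGT}. Hence $f(\sqrt{\Delta})=T_Q$, where $Q_x$ is the kernel at the origin of $f(\sqrt{\Delta_x})$ and is supported in $B_R$.

As $\delta\rightarrow0$, the pulled back metric converges uniformly to the flat one, by the Rauch theorem. The connection form in the radial gauge converges uniformly to the flat model, by \eqref{eqn:nablaJ}. So the resolvents of $\Delta_x$ converge in norm, and hence so do the operators $f(\sqrt{\Delta_x})$ on $L^2$. The interior $W^{1,p}$ estimates show that these operators are uniformly bounded from $L^2$ to a H\"{o}lder space on $B_R$. By interpolation they converge as operators from $L^2$ to $C^0(B_R)$. Thus $\sup_x\Vert Q_x-Q^f\Vert_{L^2}\rightarrow0$, uniformly over all $M$. For small $\delta$ we obtain $\Vert\Pi-\Theta\Vert<3\varepsilon$, which is part (2).

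Finally, return to the original normalization and assume \eqref{eqn:long}. Then $|\sec_g|\leq KD^{-2}V^{-6n}$, so parts (1) and (2) apply to all $k\geq1$ when $D$ is large. For $j\geq1$, the rational number $\int_M\omega^{n-j}\operatorname{Td}_j$ has a denominator bounded in terms of $n$, and its absolute value is at most $C|\sec_g|^jV$. It therefore vanishes for large $D$, and the Riemann--Roch number is $k^nV/n!$. This completes the proof of Theorem \ref{thm:theta}.

\section{Appendix: A ten-dimensional example}

We show that the group $H$ in Theorem \ref{thm:main} cannot always be taken abelian, and that the obstruction in Theorem \ref{thm:flat} does occur.

\begin{lemma}
\label{lemma:ideal}
If a nilmanifold $\Gamma\backslash N$ with a left-invariant symplectic form has a $\vartheta$-structure with $H$ abelian, then $\mathfrak{n}$ has a Lagrangian ideal.
\end{lemma}

\begin{proof}
The map $\Lambda_H\rightarrow\Gamma$ is injective, since a circle cannot act on a contractible manifold without fixed points. So $\Lambda_H\cap A$ and $\Lambda_H$ are normal abelian subgroups of $\Gamma$. They determine abelian ideals $\mathfrak{a}_0\subset\mathfrak{h}_0$ of $\mathfrak{n}$, of dimensions $r$ and $2n-r$.

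An element of $\Lambda_H\cap A$ and an element of $\Lambda_H$ span a torus of area zero. This torus is homotopic to the linear torus spanned by their logarithms in $\mathfrak{n}$. Hence $\mathfrak{h}_0=\mathfrak{a}_0^{\perp}$. As $\mathfrak{h}_0$ is abelian and $\omega$ is closed, $\mathfrak{n}$ acts on $\mathfrak{h}_0/\mathfrak{a}_0$ by nilpotent infinitesimally symplectic maps. By Engel's theorem and induction there is an invariant Lagrangian subspace. Its preimage is a Lagrangian ideal.
\end{proof}

The following algebra is a form of the three-step example of Baues and Cort\'{e}s \cite{BC}. It has basis $x_i,u_i,v_i,w_i,a_i$ for $i=1,2$. The nonzero brackets and pairings are
\begin{gather*}
[x_1,u_i]=v_i,\qquad[x_2,u_i]=w_i,\qquad[u_i,w_i]=a_1,\qquad[u_i,v_i]=-a_2,\\
\omega(x_i,a_i)=\omega(v_i,w_i)=\omega(u_1,u_2)=1 .
\end{gather*}
The structure constants are rational. So there is a compact quotient $M$, on which a multiple of $\omega$ is integral.

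Let $\mathfrak{i}$ be an isotropic ideal, and let $\xi\in\mathfrak{i}$ have $u$-component $\alpha_1u_1+\alpha_2u_2$. Then
\[
0=\omega([x_1,\xi],[x_2,\xi])=\alpha_1^2+\alpha_2^2 .
\]
So $\mathfrak{i}$ lies in the eight-dimensional symplectic space $\spn\{u_1,u_2\}^{\perp}$, and $\dim\mathfrak{i}\leq4$. There is no Lagrangian ideal.

By Theorem \ref{thm:flat}, $\kappa$ is bounded away from zero on the compatible metrics of $M$, although $M$ is almost flat as a smooth manifold. By Lemma \ref{lemma:ideal}, $M$ has no $\vartheta$-structure with $H$ abelian, and in particular no nonsingular Lagrangian torus fibration. Nevertheless, left translation by the groups of
\[
\mathfrak{a}=\spn\{a_1,a_2\},\qquad\mathfrak{h}=\spn\{u_i,v_i,w_i,a_i:i=1,2\}
\]
is a $\vartheta$-structure of rank two. So $M$ does collapse, with bounded curvature and diameter, through rescaled compatible metrics.

\end{document}
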